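\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\E{{\mathbb E}}
\def\EE{{\mathcal E}}
\def\1{{\mathbf 1}}
\def\eps{{\varepsilon}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\dist}{\operatorname{dist}}

\title{Every analytic set is the sum range of a series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The sums of the convergent rearrangements of a series in a finite-dimensional space form an affine
subspace. In infinite dimension many other sets appear; J. O. Wojtaszczyk showed that all finite
sets do. We determine the whole class: a subset of an infinite-dimensional Banach space is the sum
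range of a series if and only if it is analytic. For a nonempty set the norms of the terms can be
kept below any prescribed positive sequence that is not square summable. This cannot be improved in
Hilbert space, and we find the optimal exponent of summability in every Banach space.
\end{abstract}

\section{Introduction}

The {\em sum range} of a series $\sum x_i$ in a Banach space $X$ is the set of the sums of all its
convergent rearrangements. By the L\'evy--Steinitz theorem the sum range of a convergent series is
an affine subspace when $\dim X<\infty$. Banach asked whether this remains true in infinite
dimension, and Marcinkiewicz gave a counterexample in $L_2[0,1]$. Later V. M. Kadets \cite{VK} found
counterexamples in all infinite-dimensional spaces, and M. I. Ostrovskii found a sum range that is
not closed (see \cite{KK} for this history). An example of M. I. Kadets, verified by
K. Wo\'zniakowski \cite{KW} and by P. A. Kornilov \cite{Ko}, has exactly two sums. Kornilov also
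obtained arithmetic progressions and finite-dimensional lattices. Then J. O. Wojtaszczyk \cite{W}
proved that every finite subset of an infinite-dimensional Banach space is a sum range, and noted
that the problem of describing all sum ranges was open. We know of no later result of greater
generality.

This paper solves that problem. Recall that a subset of $X$ is {\em analytic} if it is empty or is a
continuous image of a complete separable metric space. We prove that {\em in every
infinite-dimensional Banach space the sum ranges are exactly the analytic sets} (Theorem \ref{main}
and Corollary \ref{char}). Thus every separable Borel set is a sum range. In a separable space this
includes the balls, the spheres, the complement of a point and some dense proper linear subspaces.
There are also sum ranges that are not Borel. Moreover, if the set is nonempty and $\alpha_i>0$
satisfy $\sum\alpha_i^2=\infty$, the series can be chosen convergent and with $\|x_i\|\le\alpha_i$.
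The exponent $2$ can be lowered to the supremum of the types of $X$, and no further (Corollary
\ref{sharp}). For the mere existence of a non-affine sum range, results with control of the norms
were known before; see \cite[Chapter 7]{KK}.

Two ideas are borrowed. Blocks of terms indexed by product sets, which can be used up either by rows
or by columns, come from the example of M. I. Kadets and are also the basis of \cite{W}. The use of
Dvoretzky's theorem to reach an arbitrary space goes back to \cite{VK}. In contrast to \cite{W}, we
cannot build an example in $L_2$ and transfer it afterwards, because the prescribed set may span the
whole of $X$.

All spaces are real; a complex space is regarded as a real one. We write $\N=\{1,2,\ldots\}$. The
symbol $\|\cdot\|_p$ denotes the $L_p$ norm on a finite probability space, which will be clear from
the context. We say that $\ell_p$ is {\em finitely representable} in $X$ if for all $n$ and $\eta>0$
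some subspace of $X$ is $(1+\eta)$-isomorphic to $\ell_p^n$. By Dvoretzky's theorem \cite{D} this
holds for $p=2$ whenever $\dim X=\infty$.

\section{The example of M. I. Kadets and matchings}\label{sec:kadets}

We first recall the two-point example, in the form given in \cite{W}. Its proof will not be needed,
but it explains our definitions. On the cube $[0,1]^\N$ let $a^n_m$, $1\le m\le n$, be the indicator
of the set $\{t:\frac{m-1}{n}<t_n<\frac mn\}$, and let $b^n_{m,j}=-a^n_ma^{n+1}_j$. For a fixed $n$
the functions $a^n_m$ form a block $\mathcal A_n$ with sum $\1$, and the functions $b^n_{m,j}$ form
a block $\mathcal B_n$ with sum $-\1$. The block $\mathcal B_n$ can be cancelled, with small partial
sums, either row by row against $\mathcal A_n$ or column by column against $\mathcal A_{n+1}$. So the
blocks are the vertices of an infinite path
$\mathcal A_1,\mathcal B_1,\mathcal A_2,\mathcal B_2,\ldots$, and the two sums $0$ and $\1$
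correspond to the two ways of pairing off all distant vertices of this path.

We shall replace the path by a hypergraph. A {\em system} in $X$ consists of
\begin{itemize}
\item a countably infinite set $V$ of {\em vertices};
\item a family $\EE$ of two- or three-element subsets of $V$, called {\em edges}, such that each
vertex belongs to at least one and to only finitely many edges;
\item a {\em weight} $w(v)\in X$ for each vertex and a {\em toll} $\tau_e\in[0,1]$ for each edge.
\end{itemize}
For a finite set $U\subset V$ put $w(U)=\sum_{v\in U}w(v)$. As a part of the definition we require
that for some functional $f\in X^*$
\begin{equation}\label{cone}
\|w(e)\|\le f(w(e))\qquad\mbox{for all }e\in\EE .
\end{equation}
A family $M\subset\EE$ is an {\em admissible matching} if
\begin{itemize}
\item[(M1)] the edges of $M$ are pairwise disjoint and $F_M=V\setminus\bigcup M$ is finite;
\item[(M2)] $\sum_{e\in M}\|w(e)\|<\infty$;
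\item[(M3)] for every $\eta>0$ only finitely many $e\in M$ have $\tau_e>\eta$.
\end{itemize}
Its {\em value} is
$$\val(M)=w(F_M)+\sum_{e\in M}w(e).$$
The path above, with weights $\pm\1$, zero tolls and $f=0$, is a system whose admissible matchings
have the values $0$ and $\1$.

\begin{thm}\label{real}
Let $1\le p\le2$, let $\ell_p$ be finitely representable in $X$, and let $\alpha_i>0$ satisfy
$\sum\alpha_i^p=\infty$. Given a system in $X$ and an admissible matching $M_0$, there is a series
$\sum x_i$ with $\|x_i\|\le\alpha_i$ which converges to $\val(M_0)$ and whose sum range is the set
of the values of all admissible matchings.
\end{thm}

In Section \ref{sec:series} we construct the series and show that every value is attained. In
Section \ref{sec:other} we show that there are no other sums. In Section \ref{sec:analytic} we find
a system with a prescribed analytic set of values.

\section{The series of a system}\label{sec:series}

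Fix the data of Theorem \ref{real} and identify $V$ with $\N$. Let $\EE_v$ be the set of edges
containing $v$, let $d_v=|\EE_v|$, and let $\Gamma_v=\bigcup\EE_v$, so that $v\in\Gamma_v$. Every
vertex will be replaced by a finite block of terms. Each term will carry a share of the weight of
its vertex, together with a control part which becomes large when the blocks are used in a forbidden
way.

We begin with constants that depend only on the system. Put
$$\eps_v=\frac{2^{-v}}{10(1+\|w(v)\|)},\qquad \kappa_e=\min_{v\in e}\frac{\eps_v}{3d_v},\qquad
\delta_v=\min_{e\in\EE_v}\frac{\kappa_e^2}{13d_v}.$$
Thus $\eps_v\le\frac1{20}$, $\sum_v\eps_v\|w(v)\|\le1$, and $\delta_v\le\kappa_e/2$ for $v\in e$.
For $k\ge0$ put
$$R_k=\bigcup_{v\le k}\Gamma_v,\qquad W_k=1+\sum_{v\in R_k}\|w(v)\|,\qquad T_k=kW_k .$$
The sets $R_k$ are finite, and $T_k$ increases to infinity. Next let
$$\lambda_v=\frac{(d_v+1)T_v}{\delta_v^2}\ge1,\qquad
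\Lambda_v=\|w(v)\|+32d_v\sum_{u\in\Gamma_v}d_u\lambda_u .$$
Finally, for each edge $e$ choose an integer $m_e\ge4$ with
\begin{equation}\label{me}
m_e^{-1/p}\sum_{v\in e}\Lambda_v\le\frac1{\min e},
\end{equation}
and give $\Omega_e=\{1,\ldots,m_e\}$ the uniform probability measure.

Now we define the blocks. A {\em cell} is a pair $(v,\omega)$ with $v\in V$ and
$\omega\in\prod_{e\in\EE_v}\Omega_e$. Arrange all cells in a sequence as follows. First come the
cells of the vertices in $F_{M_0}$. Then we go through the edges $e\in M_0$ in the order of
increasing $\min e$. For each of them we list the cells $(v,\omega)$ with $v\in e$ and $\omega_e=1$,
then those with $\omega_e=2$, and so on up to $m_e$. Since $\sum\alpha_i^p=\infty$, we can cut $\N$
into consecutive finite intervals $C_{v,\omega}$, one for each cell and in this order, so that
$\sum_{i\in C_{v,\omega}}\alpha_i^p\ge\Lambda_v^p$. The {\em block} of $v$ is the finite set
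$C_v=\bigcup_\omega C_{v,\omega}$. For $i\in C_{v,\omega}$ and $e\in\EE_v$ put
$$\xi_{v,e}(i)=\omega_e,\qquad
\mu_v(\{i\})=\frac{\alpha_i^p}{\sum_{j\in C_{v,\omega}}\alpha_j^p}\prod_{e'\in\EE_v}\frac1{m_{e'}}.$$
Then $\mu_v$ is a probability measure on $C_v$. The random variables $\xi_{v,e}$, $e\in\EE_v$, are
independent and uniformly distributed on the sets $\Omega_e$, and
\begin{equation}\label{atoms}
0<\mu_v(\{i\})\le\min\Big\{\frac14,\frac{\alpha_i^p}{\Lambda_v^p}\Big\}\qquad\mbox{for }i\in C_v .
\end{equation}

For a finite set $I\subset\N$ we define a number $\theta_v(I)$, functions $g_{v,e}(I)$ on $\Omega_e$
for $e\in\EE_v$, and a function $r_v(I)$ on $C_v$ by
\begin{align}
\theta_v(I)&=\mu_v(I\cap C_v),\nonumber\\
g_{v,e}(I)(j)&=\mu_v(I\cap C_v\mid\xi_{v,e}=j)-\theta_v(I),\nonumber\\
\1_{I\cap C_v}&=\theta_v(I)+\sum_{e\in\EE_v}g_{v,e}(I)\circ\xi_{v,e}+r_v(I).\label{decomp}
\end{align}
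Note that $|g_{v,e}(I)|\le1$ and $|r_v(I)|\le d_v+1$ pointwise. The {\em control vector} $z_v(I)$ is
the tuple with the following components:
\begin{align*}
&\lambda_vr_v(I)\in L_p(C_v),\\
&\lambda_v\big(g_{v,e}(I)-g_{u,e}(I)\big)\in L_p(\Omega_e)
 &&\mbox{for }e\in\EE_v,\ u\in e\setminus\{v\},\\
&\tau_e\,g_{v,e}(I)\in L_p(\Omega_e)&&\mbox{for }e\in\EE_v .
\end{align*}
There are at most $4d_v$ components. We regard $z_v(I)$ as an element of the $\ell_p$-sum $Z_v$ of
these spaces, which is isometric to some $\ell_p^n$. Both $\theta_v$ and $z_v$ are additive
functions of $I$, and
\begin{equation}\label{vanish}
z_v(I)=0\quad\mbox{if }I\cap C_u\in\{\emptyset,C_u\}\mbox{ for every }u\in\Gamma_v .
\end{equation}
In particular, for a given $I$ only finitely many $z_v(I)$ are nonzero.

The control vectors are placed in $X$ by the usual argument of Mazur.

\begin{lemma}\label{embed}
There are linear maps $J_v:Z_v\to\ker f$ with $\|z\|\le\|J_vz\|\le2\|z\|$ such that for every
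finitely nonzero sequence $z_v\in Z_v$ and every $m$
\begin{equation}\label{fdd}
\Big\|\sum_{v\le m}J_vz_v\Big\|\le2\Big\|\sum_vJ_vz_v\Big\|,\qquad
\|z_m\|\le4\Big\|\sum_vJ_vz_v\Big\|.
\end{equation}
\end{lemma}

\begin{proof}
Every subspace $Y\subset X$ of finite codimension $c$ contains a $2$-isomorphic copy of $\ell_p^n$.
Indeed, take such a copy of $\ell_p^{n(c+1)}$ in $X$ and split its basis into $n$ groups of $c+1$
vectors. The span of each group contains a nonzero vector of $Y$, and $n$ disjointly supported
nonzero vectors in $\ell_p$ span an isometric copy of $\ell_p^n$.

Suppose $J_1,\ldots,J_m$ are chosen. Take a finite set $\Phi_m$ of norm one functionals such that
$\|y\|\le2\max_{\phi\in\Phi_m}|\phi(y)|$ for $y\in\sum_{v\le m}J_vZ_v$. Choose $J_{m+1}$ with range
in the common kernel of $f$ and of all functionals in $\Phi_1\cup\dots\cup\Phi_m$. The functionals
in $\Phi_m$ then vanish on $J_vZ_v$ for all $v>m$. This gives the first inequality in (\ref{fdd}),
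and the second follows from the first.
\end{proof}

We can now define the series. For finite $I\subset\N$ let
$$y(I)=\sum_v\theta_v(I)w(v),\qquad z(I)=\sum_vJ_vz_v(I),\qquad x(I)=y(I)+z(I),$$
and put $x_i=x(\{i\})$. By additivity $\sum_{i\in I}x_i=x(I)$.

\begin{prop}\label{small}
If $I\subset C_v$, then $\|x(I)\|\le\Lambda_v\mu_v(I)^{1/p}$. In particular $\|x_i\|\le\alpha_i$ for
all $i$.
\end{prop}

\begin{proof}
Let $t=\mu_v(I)^{1/p}=\|\1_I\|_p$, so that $\theta_v(I)\le t$. Conditional expectations are
contractions in $L_p$. Hence $\|g_{v,e}(I)\|_p\le2t$ and $\|r_v(I)\|_p\le(2+2d_v)t\le4d_vt$. For
$u\ne v$ the objects $\theta_u(I)$, $g_{u,e}(I)$ and $r_u(I)$ vanish. So each component of $z_u(I)$
has norm at most $4d_v\lambda_ut$. It follows that $\|z_u(I)\|\le16d_vd_u\lambda_ut$ for
$u\in\Gamma_v$, while $z_u(I)=0$ for the other $u$. Since $\|J_u\|\le2$, this gives the first claim.
The second follows from (\ref{atoms}).
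\end{proof}

\begin{prop}\label{attain}
The value of every admissible matching belongs to the sum range of $\sum x_i$. In its original order
the series converges to $\val(M_0)$.
\end{prop}

\begin{proof}
Let $M$ be admissible. For $e\in M$ and $j\in\Omega_e$ put
$$B_{e,j}=\bigcup_{v\in e}\{i\in C_v:\xi_{v,e}(i)=j\}.$$
List first the blocks of the vertices in $F_M$. Then, for the edges $e\in M$ in the order of
increasing $\min e$, list the sets $B_{e,1},\ldots,B_{e,m_e}$, each in an arbitrary order. For
$M=M_0$ the natural order of $\N$ is of this form.

Consider an initial segment of the list that ends inside $B_{e,j}$. Write it as $I'\cup I''$, where
$I'$ consists of everything before $B_{e,j}$ and $I''\subset B_{e,j}$. Proposition \ref{small} and
(\ref{me}) give $\|x(I'')\|\le1/\min e$. For $v\notin e$ the set $I'\cap C_v$ is empty or equals
$C_v$, and for $v\in e$ it equals $\{\xi_{v,e}<j\}$. Hence $r_v(I')=0$ for all $v$, and
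$g_{v,e'}(I')=0$ whenever $e'\neq e$. Moreover $g_{v,e}(I')$ is the same function for all $v\in e$.
The only components of the control vectors that can be nonzero are therefore $\tau_eg_{v,e}(I')$,
$v\in e$, and so $\|z(I')\|\le6\tau_e$. Finally
$$y(I')=w(F_M)+\sum_{e'\in M,\ \min e'<\min e}w(e')+\frac{j-1}{m_e}\,w(e).$$
By (M2) and (M3) the partial sums converge to $\val(M)$.
\end{proof}

\section{Auxiliary lemmas}

To exclude all other sums we need three elementary lemmas. The first says that a set whose indicator
is nearly a sum of functions of independent variables depends essentially on just one of them, and
that this variable cannot change as the set grows. For a single set this is a statement of the same
kind as the Friedgut--Kalai--Naor theorem \cite{FKN}; compare also Lemma 3 of \cite{W}.

\begin{lemma}\label{dictator}
Let $\xi_1,\ldots,\xi_d$ be independent random variables on a finite probability space, and let
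$S\subset S'$ be events. Write
$$\1_S=\theta+\sum_{l=1}^dg_l+r,\qquad\mbox{where }\theta=\E\1_S,\quad
g_l=\E(\1_S\mid\xi_l)-\theta,$$
and define $\theta',g_l',r'$ in the same way for $S'$. If $\|r\|_2\le\delta$ and
$\|r'\|_2\le\delta$, then $\|g_j\|_2\|g'_k\|_2\le3\delta$ whenever $j\ne k$.
\end{lemma}

\begin{proof}
Put $h=\1_S-r$, $h'=\1_{S'}-r'$ and $\psi=g_jg'_k$. Then $|\psi|\le1$, and by independence the
number $t=\|\psi\|_2$ equals $\|g_j\|_2\|g'_k\|_2$. Since $g_j$ and $g_k'$ have mean zero, $\psi$ is
orthogonal to every function that does not involve both $\xi_j$ and $\xi_k$. Therefore
$\E(h\psi)=0$, that is, $\E(\1_S\psi)=\E(r\psi)$. For the same reason only two terms survive in the
expansion of $\E(hh'\psi)$:
$$\E(hh'\psi)=\E\big((g_jg_k'+g_kg_j')\psi\big)=t^2+\E(g_jg_j')\,\E(g_kg_k').$$
On the other hand, $S\subset S'$ gives $hh'=\1_S-\1_Sr'-r\1_{S'}+rr'$. Hence
$$\E(hh'\psi)=\E\big((r(1-\1_{S'})-\1_Sr'+rr')\psi\big)\le2\delta t+\delta^2 .$$
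We have shown that
\begin{equation}\label{quad}
t^2+\E(g_jg_j')\,\E(g_kg_k')\le2\delta t+\delta^2 .
\end{equation}
When the two events coincide, the left side equals $2t^2$, and (\ref{quad}) yields
$t\le\frac{1+\sqrt3}2\delta\le\sqrt2\,\delta$. Applying this special case to $S$ and to $S'$ we get
$$|\E(g_jg_j')\,\E(g_kg_k')|\le\|g_j\|_2\|g_k\|_2\cdot\|g_j'\|_2\|g_k'\|_2\le2\delta^2 .$$
So in general (\ref{quad}) gives $t^2\le2\delta t+3\delta^2$, which means $t\le3\delta$.
\end{proof}

\begin{lemma}\label{integer}
Let $S$ and $S'$ be events in two finite probability spaces. Let $\xi$ and $\xi'$ be random
variables on these spaces, both uniformly distributed on a finite set $\Omega$. For any real numbers
$\theta,\theta'$ and real functions $g,g'$ on $\Omega$,
$$\dist(\theta-\theta',\Z)\le\|\1_S-\theta-g\circ\xi\|_2+\|\1_{S'}-\theta'-g'\circ\xi'\|_2+\|g-g'\|_2 .$$
\end{lemma}

\begin{proof}
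At every point of $\Omega$ we have
$$\dist(\theta-\theta',\Z)\le\dist(\theta+g,\Z)+\dist(\theta'+g',\Z)+|g-g'|.$$
Take norms in $L_2(\Omega)$. The function $\dist(\theta+g,\Z)$ has the same distribution as
$\dist(\theta+g\circ\xi,\Z)$, which is at most $|\1_S-\theta-g\circ\xi|$. The second term is
estimated in the same way.
\end{proof}

\begin{lemma}\label{steps}
Let $t_0=0,t_1,t_2,\ldots$ be a finite or infinite real sequence, and let $\eps\le\frac1{20}$. If
$|t_{n+1}-t_n|\le\frac14$ and $\dist(t_n,\Z)\le\eps$ for all $n$, then $|t_n|\le\eps$ for all $n$.
\end{lemma}

\begin{proof}
If $|t_n|\le\eps$, then $|t_{n+1}|<\frac12$, so the integer nearest to $t_{n+1}$ is $0$.
\end{proof}

\section{The other rearrangements}\label{sec:other}

Fix a permutation $\sigma$ of $\N$ and put $I_n=\{\sigma(1),\ldots,\sigma(n)\}$, $I_0=\emptyset$.
For $k\ge0$ and $N\in\N\cup\{\infty\}$ we say that $\sigma$ is {\em $(k,N)$-regular} if
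$$\|z_v(I_n)\|\le T_v\qquad\mbox{for all $v>k$ and all $0\le n<N$}.$$
We first show that a regular permutation uses the blocks according to a matching.

\begin{prop}\label{structure}
If $\sigma$ is $(k,N)$-regular, there is a family $M$ of pairwise disjoint edges such that for all
$n<N$:
\begin{itemize}
\item[(i)] if $v\notin R_k$ and $v\notin\bigcup M$, then $\theta_v(I_n)\le\eps_v$;
\item[(ii)] if $u,v\in e\in M$, then $|\theta_v(I_n)-\theta_u(I_n)|\le\eps_v$;
\item[(iii)] if $v\in e\in M$ and $\frac13\le\theta_v(I_n)\le\frac23$, then
$\|z_v(I_n)\|\ge\tau_e/9$.
\end{itemize}
\end{prop}

\begin{proof}
Throughout the proof $n<N$. The functions $r_v(I_n)$ and $g_{v,e}(I_n)-g_{u,e}(I_n)$ are bounded by
$d_v+1$, and every function $h$ satisfies $\|h\|_2^2\le\|h\|_\infty\|h\|_p$. So regularity and the
choice of $\lambda_v$ give
\begin{equation}\label{precise}
\|r_v(I_n)\|_2\le\delta_v,\quad\|g_{v,e}(I_n)-g_{u,e}(I_n)\|_2\le\delta_v
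\qquad\mbox{for }v>k,\ u\in e\in\EE_v .
\end{equation}
Let $M$ consist of the edges $e\subset\{k+1,k+2,\ldots\}$ such that
$\|g_{u,e}(I_{n_e})\|_2\ge\kappa_e$ for some $u\in e$ and some $n_e<N$.

Let $v\in e\in M$. By (\ref{precise}) we have
$\|g_{v,e}(I_{n_e})\|_2\ge\kappa_e-\delta_v\ge\kappa_e/2$. One of the sets $I_n\cap C_v$ and
$I_{n_e}\cap C_v$ contains the other, so Lemma \ref{dictator} gives
\begin{equation}\label{others}
\|g_{v,e'}(I_n)\|_2\le\frac{6\delta_v}{\kappa_e}\le\frac{\kappa_e}{2d_v}
\qquad\mbox{for all }e'\in\EE_v\setminus\{e\}.
\end{equation}
If such an edge $e'$ belonged to $M$, then (\ref{others}) with $n=n_{e'}$ would give
$\kappa_{e'}/2\le6\delta_v/\kappa_e$. This is impossible, since $\kappa_e\kappa_{e'}\ge13\delta_v$.
Hence the edges of $M$ are pairwise disjoint. From (\ref{decomp}), (\ref{precise}) and
(\ref{others}) we also get
\begin{equation}\label{one}
\|\1_{I_n\cap C_v}-\theta_v(I_n)-g_{v,e}(I_n)\circ\xi_{v,e}\|_2\le\delta_v+\frac{\kappa_e}2\le\kappa_e
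\qquad\mbox{for }v\in e\in M .
\end{equation}

To prove (i), note that for $v\notin R_k$ every edge $e\in\EE_v$ lies in $\{k+1,k+2,\ldots\}$. None
of these edges is in $M$, so $\|g_{v,e}(I_n)\|_2<\kappa_e$ for each of them. Writing
$\theta=\theta_v(I_n)$ and using (\ref{decomp}), we obtain
$$\dist(\theta,\Z)\le\sqrt{\theta(1-\theta)}=\|\1_{I_n\cap C_v}-\theta\|_2
\le\delta_v+\sum_{e\in\EE_v}\kappa_e\le\eps_v .$$
By (\ref{atoms}) the sequence $\theta_v(I_n)$ has steps of size at most $\frac14$, so Lemma
\ref{steps} applies.

For (ii), Lemma \ref{integer} together with (\ref{one}) and (\ref{precise}) gives
$$\dist(\theta_v(I_n)-\theta_u(I_n),\Z)\le2\kappa_e+\delta_v\le3\kappa_e\le\eps_v ,$$
and we use Lemma \ref{steps} again.

In the situation of (iii) we have $\|\1_{I_n\cap C_v}-\theta_v(I_n)\|_2\ge\sqrt2/3$. As
$\kappa_e\le\frac1{60}$, (\ref{one}) gives $\|g_{v,e}(I_n)\|_2\ge\frac13$. Since
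$|g_{v,e}(I_n)|\le1$, it follows that $\|g_{v,e}(I_n)\|_p\ge\frac19$. It remains to recall that
$\tau_eg_{v,e}(I_n)$ is a component of $z_v(I_n)$.
\end{proof}

Let $M$ be as in the proposition and let $n<N$. For $e\in M$ put $t_e(n)=\theta_{\min e}(I_n)$. Put
$\eta_v(n)=\theta_v(I_n)-t_e(n)$ if $v\in e\in M$, and $\eta_v(n)=\theta_v(I_n)$ if
$v\notin\bigcup M$. Then
\begin{equation}\label{split}
y(I_n)=\sum_{e\in M}t_e(n)w(e)+\sum_v\eta_v(n)w(v),
\end{equation}
where both sums have finitely many nonzero terms. By (i) and (ii),
\begin{equation}\label{eta}
|\eta_v(n)|\le\eps_v\quad\mbox{for }v\notin R_k,\qquad|\eta_v(n)|\le1\quad\mbox{for }v\in R_k .
\end{equation}
In particular the second sum in (\ref{split}) has norm at most $W_k$.

It is not yet clear that a convergent rearrangement is regular. The weights may span all of $X$, so
a large vector $z(I_n)$ might be cancelled by $y(I_n)$. Condition (\ref{cone}) was introduced to
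prevent this.

\begin{prop}\label{bound}
Suppose that $K=\sup_n\|x(I_n)\|<\infty$.
\begin{itemize}
\item[(a)] If $\sigma$ is $(k,N)$-regular and $M$ is as above, then for all $n<N$ and all $v$
$$\sum_{e\in M}t_e(n)\|w(e)\|\le\|f\|(K+W_k),\qquad\|z_v(I_n)\|\le4(1+\|f\|)(K+W_k).$$
\item[(b)] The permutation $\sigma$ is $(k,\infty)$-regular for some $k$.
\end{itemize}
\end{prop}

\begin{proof}
(a) We have $f(y(I_n))=f(x(I_n))$, because $z(I_n)\in\ker f$. Since $t_e(n)\ge0$, (\ref{cone}) and
(\ref{split}) give
$$\sum_{e\in M}t_e(n)\|w(e)\|\le f(x(I_n))-f\Big(\sum_v\eta_v(n)w(v)\Big)\le\|f\|(K+W_k).$$
Hence $\|y(I_n)\|\le\|f\|(K+W_k)+W_k$, and so $\|z(I_n)\|\le(1+\|f\|)(K+W_k)$. Now apply
(\ref{fdd}).

(b) Fix a finite $N$. Let $k\ge0$ be the least integer such that $\|z_v(I_n)\|\le T_{k+1}$ for all
$v$ and all $n<N$. It exists because only finitely many of these vectors are nonzero. Then $\sigma$
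is $(k,N)$-regular. If $k\ge1$, the minimality of $k$ and part (a) give
$$kW_k=T_k<4(1+\|f\|)(K+W_k)\le4(1+\|f\|)(K+1)W_k .$$
So $k\le k_0$, where the integer $k_0=\lceil4(1+\|f\|)(K+1)\rceil$ does not depend on $N$. Therefore
$\|z_v(I_n)\|\le T_{k_0+1}$ for all $v$ and $n$, and $\sigma$ is $(k_0,\infty)$-regular.
\end{proof}

\begin{prop}\label{noother}
If $\sum x_{\sigma(i)}$ converges, then its sum is the value of an admissible matching.
\end{prop}

\begin{proof}
The partial sums are bounded, so $\sigma$ is $(k,\infty)$-regular for some $k$. Let $M$ be given by
Proposition \ref{structure} with $N=\infty$. For each $v$ we have $\theta_v(I_n)=1$ for all large
$n$. Thus (i) shows that $F_M\subset R_k$, which proves (M1). Letting $n\to\infty$ in the first
inequality of Proposition \ref{bound}(a), we obtain (M2).

As $n\to\infty$ we have $t_e(n)\to1$. Also $\eta_v(n)\to1$ for $v\in F_M$, and $\eta_v(n)\to0$ for
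the other $v$. By (M2) and (\ref{eta}) we may use dominated convergence in (\ref{split}). Hence
$y(I_n)\to\val(M)$, and consequently $z(I_n)=x(I_n)-y(I_n)$ is a Cauchy sequence.

We claim that $z(I_n)\to0$. Given $n$, choose $m$ so that $z_v(I_n)=0$ for $v>m$. By
(\ref{vanish}), for all large $n'$ we have $z_v(I_{n'})=0$ for every $v\le m$. For such $n'$ the
first inequality in (\ref{fdd}) gives $\|z(I_n)\|\le2\|z(I_n)-z(I_{n'})\|$. The claim now follows
from the Cauchy property. So the rearranged series converges to $\val(M)$.

It remains to check (M3). Let $e\in M$. The sequence $t_e(n)$ rises from $0$ to $1$ by steps of size
at most $\frac14$, so $t_e(n(e))\in[\frac13,\frac23]$ for some $n(e)$. By (iii) and (\ref{fdd}),
$$\tau_e\le36\,\|z(I_{n(e)})\| .$$
Each $I_n$ meets only finitely many blocks, so only finitely many $e\in M$ have $n(e)\le n$. Since
$z(I_n)\to0$, condition (M3) follows.
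\end{proof}

Propositions \ref{small}, \ref{attain} and \ref{noother} together prove Theorem \ref{real}.

\section{Analytic sets}\label{sec:analytic}

We now build a system whose matchings describe successive approximations to a point of a given
analytic set. Since each vertex lies in only finitely many edges, we must allow an approximation to
wait until the next one becomes available. The tolls will forbid waiting forever.

\begin{prop}\label{system}
Let $A$ be a nonempty analytic subset of a Banach space $X\ne\{0\}$. There is a system in $X$ for
which $A$ is the set of the values of all admissible matchings.
\end{prop}

\begin{proof}
Let $\varphi$ be a continuous map of a complete separable metric space $(P,\rho)$ onto $A$. Adding
$\|\varphi(b)-\varphi(b')\|$ to $\rho(b,b')$ preserves both the topology and the completeness. So we
may assume that $\varphi$ is $1$-Lipschitz. Let $(b_j)$ be a dense sequence in $P$, with repetitions
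allowed. Fix $x_*\in X$ and $f_*\in X^*$ with $\|x_*\|=\|f_*\|=f_*(x_*)=1$.

A {\em state} is a pair $s=(j,l)\in\N^2$, and $l$ is its {\em depth}. We write $s\to s'$ if either
$s'=s$, or $s'=(j',l+1)$ and $\rho(b_j,b_{j'})\le2^{-l}$. Put
$$c(j,l)=\varphi(b_j)-2^{2-l}x_* .$$
If $s\to s'$ and $s'\ne s$, then $c(s')-c(s)=\varphi(b_{j'})-\varphi(b_j)+2^{1-l}x_*$, and so
\begin{equation}\label{move}
\|c(s')-c(s)\|\le3\cdot2^{-l}\le3f_*(c(s')-c(s)).
\end{equation}

Let $\Sigma_n=\{1,\ldots,n\}^2$. The vertices of {\em level} $n\in\N$ are the symbols $G_n$,
$U_{n,s}$ and $D_{n,s}$, where $s\in\Sigma_n$. Their weights are
$$w(G_n)=0,\qquad w(U_{n,s})=c(s),\qquad w(D_{n,s})=-c(s).$$
There are two kinds of edges:
\begin{itemize}
\item {\em idle edges} $\{U_{n,s},D_{n,s}\}$, with toll $0$;
\item {\em transitions} $\{G_n,D_{n,s},U_{n+1,s'}\}$, where $s\in\Sigma_n$, $s'\in\Sigma_{n+1}$ and
$s\to s'$. The toll is $2^{-l}$, where $l$ is the depth of $s$.
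\end{itemize}
Every vertex lies in at least one and in finitely many edges. An idle edge has weight $0$ and a
transition has weight $c(s')-c(s)$. So (\ref{move}) gives (\ref{cone}) with $f=3f_*$, and we have
defined a system.

Let $M$ be an admissible matching, and let $n_0$ exceed the levels of all vertices in $F_M$. For
$n\ge n_0$ the vertex $G_n$ lies in exactly one edge of $M$, say
$e_n=\{G_n,D_{n,s_n},U_{n+1,s_n'}\}$. The vertex $D_{n+1,s_n'}$ also lies in an edge of $M$. This
cannot be its idle edge, which meets $e_n$. So it is a transition containing $G_{n+1}$, that is,
$e_{n+1}$. Thus $s_{n+1}=s_n'$, and in particular $s_n\to s_{n+1}$.

Let $V_n$ be the set of vertices of level at most $n$, so that $w(V_n)=0$. For $n\ge n_0$ the only
edge of $M$ meeting both $V_n$ and its complement is $e_n$. Hence $F_M$ and the edges of $M$ that
meet $V_n$ partition the set $V_n\cup\{U_{n+1,s_{n+1}}\}$, whose weight is $c(s_{n+1})$. By (M2) we
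conclude that
\begin{equation}\label{value}
\val(M)=\lim_{n\to\infty}c(s_n).
\end{equation}
Write $s_n=(j_n,l_n)$. Condition (M3) forces $l_n\to\infty$. For $n'>n$ we have
$\rho(b_{j_n},b_{j_{n'}})\le\sum_{l\ge l_n}2^{-l}$, so $b_{j_n}$ converges to some $b\in P$. By
(\ref{value}), $\val(M)=\varphi(b)\in A$.

Conversely, let $b\in P$. For each $l$ choose $j(l)$ with $\rho(b_{j(l)},b)\le2^{-l-1}$. Then
$(j(l),l)\to(j(l+1),l+1)$. Take $n_1<n_2<\ldots$ with $n_l\ge\max\{j(l),l\}$, and put
$s_n=(j(l),l)$ for $n_l\le n<n_{l+1}$. Then $s_n\in\Sigma_n$ and $s_n\to s_{n+1}$ for $n\ge n_1$.
Let $M$ consist of the edges
$$\{G_n,D_{n,s_n},U_{n+1,s_{n+1}}\}\quad\mbox{and}\quad\{U_{n,s},D_{n,s}\},\qquad
n\ge n_1,\ s\in\Sigma_n\setminus\{s_n\}.$$
They are pairwise disjoint, and they cover everything except $U_{n_1,s_{n_1}}$ and the vertices of
level less than $n_1$. By (\ref{move}) we have $\sum_{e\in M}\|w(e)\|\le\sum_l3\cdot2^{-l}$.
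Condition (M3) holds because the depths tend to infinity. So $M$ is admissible, and
$\val(M)=\varphi(b)$ by (\ref{value}).
\end{proof}

\begin{thm}\label{main}
Let $X$ be an infinite-dimensional Banach space, and let $p\in[1,2]$ be such that $\ell_p$ is
finitely representable in $X$; one may always take $p=2$. Let $\alpha_i>0$ satisfy
$\sum\alpha_i^p=\infty$. For every analytic set $A\subset X$ and every $a\in A$ there is a series
$\sum x_i$ in $X$ which converges to $a$, has sum range $A$, and satisfies $\|x_i\|\le\alpha_i$ for
all $i$.
\end{thm}

\begin{proof}
Apply Theorem \ref{real} to the system from Proposition \ref{system} and an admissible matching
$M_0$ with value $a$.
\end{proof}

\begin{cor}\label{char}
A subset of an infinite-dimensional Banach space is the sum range of a series if and only if it is
analytic. It is the sum range of a convergent series if and only if it is analytic and nonempty.
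\end{cor}

\begin{proof}
Nonempty analytic sets are covered by Theorem \ref{main}, and the empty set is the sum range of a
series with constant nonzero terms. The converse is a routine observation. Let $X_0$ be the closed
linear span of the terms of a series $\sum x_i$; it is separable. The permutations of $\N$ form a
$G_\delta$ subset of $\N^\N$, and each partial sum depends continuously on the permutation. Hence
the pairs $(\sigma,x)$ with $\sum x_{\sigma(i)}=x$ form a Borel subset of $\N^\N\times X_0$. The sum
range is its projection to $X_0$, and projections of Borel sets in Polish spaces are analytic
\cite[Section 14]{Ke}.
\end{proof}

We finish by showing that the bound on the terms is sharp. Let $p_X\in[1,2]$ be the supremum of all
$q$ such that $X$ has Rademacher type $q$. We use two known theorems. The Maurey--Pisier theorem
\cite{MP} states that $\ell_{p_X}$ is finitely representable in every infinite-dimensional $X$.
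Chobanyan's theorem \cite{Ch} states that if $\sum x_i$ converges and $\sum\pm x_i$ converges for
almost every choice of signs, then the sum range of $\sum x_i$ is an affine subspace.

\begin{cor}\label{sharp}
Let $X$ be an infinite-dimensional Banach space, and let $A\subset X$ be a nonempty analytic set
which is not an affine subspace.
\begin{itemize}
\item[(a)] The set $A$ is the sum range of a series with $\sum\|x_i\|^q<\infty$ for all $q>p_X$. It
is not the sum range of any series with $\sum\|x_i\|^q<\infty$ for some $q<p_X$.
\item[(b)] Suppose $X$ has type $p_X$, and let $\alpha_i>0$. Then $A$ is the sum range of a series
with $\|x_i\|\le\alpha_i$ if and only if $\sum\alpha_i^{p_X}=\infty$.
\end{itemize}
\end{cor}

\begin{proof}
The existence statements follow from Theorem \ref{main} with $p=p_X$; in (a) we take
$\alpha_i=i^{-1/p_X}$. For the other statements, consider a series with sum range $A$. After a
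rearrangement we may assume that it converges. It cannot converge absolutely, which settles the case
$q\le1$. If $X$ has type $q$ and $\sum\|x_i\|^q<\infty$, then the random series $\sum\pm x_i$
converges in mean, and hence almost surely, its terms being independent. By Chobanyan's theorem $A$
would then be an affine subspace.
\end{proof}

\begin{remark}
Part (b) applies to Hilbert space with $p_X=2$, and to $\ell_q$ and $L_q[0,1]$, $1\le q<\infty$,
with $p_X=\min\{q,2\}$. It also applies to $c_0$ and $C[0,1]$ with $p_X=1$. In each of these spaces
a bound on the terms either forces the sum range to be affine or allows every nonempty analytic set.
If $X$ does not have type $p_X$, our results do not decide the borderline bounds $(\alpha_i)$ that
are $p_X$-summable but not $q$-summable for any $q<p_X$.
\end{remark}

\end{document}
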